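\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Fact}{\mathrm{Fact}}
\newcommand{\Ins}{\mathrm{Ins}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\nn}{\mathbf n}

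\begin{document}

\title{Varieties all of whose deformations are non-rational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Varieties are defined over $\C$ unless another field is named.}

\begin{abstract}
Let $X$ be a smooth projective variety, over a field containing $\C$, whose
even cohomology is generated by algebraic cycles. We prove that if $X$ deforms
to a ruled variety, then $\CH_0(X)$ is universally supported on a divisor. An
obstruction on one fibre of a family, for instance on the generic fibre, thus
shows that every fibre is non-rational. We apply this to hypersurfaces of
arbitrary odd dimension and degree at least $4$ with linearly independent
nodes, and to ample divisors in other varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^{n+1}$ be a nodal hypersurface of degree $d$. Sometimes one
can show that every such hypersurface is non-rational. The next theorem
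combines birational rigidity (see \cite{IM}, \cite{Me}) with the factoriality
bound of Cheltsov \cite{Ch}.

\begin{theorem}
A nodal quartic threefold with at most $8$ nodes is not birational to a conic
bundle. In particular, it is non-rational.
\end{theorem}

Birational rigidity requires $d$ to be close to $n$. The specialization method
of \cite{V2}, \cite{CTP} and \cite{Sc} has no such limitation, and it now
covers all $d\ge4$ in all dimensions (see \cite{Ho}, \cite{BBPZ}). However, it
speaks only about very general members of a family, and about members with a
suitable reduction. The purpose of this paper is to pass from one member of a
family to all of them.

\begin{definition}
Let $X$ be a projective variety of dimension $n$ over a field, and let $p$ be a
prime. The diagonal of $X$ is \emph{$p$-split} if
$$
\nu\,\Delta_X=Z_1+Z_2\quad\text{in }\CH_n(X\times X)
$$
for an integer $\nu$ prime to $p$ and cycles $Z_1$, $Z_2$ supported on
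$D\times X$ and $X\times D$ respectively, where $D\subsetneq X$ is closed.
\end{definition}

For smooth $X$, the diagonal is $p$-split for all $p$ if and only if $\CH_0(X)$
is universally supported on a divisor (cf.\ \cite{V3}). A variety is
\emph{ruled} if it is birational to $\PP^1\times B$ for some $B$. Our main
result is the following.

\begin{theorem}\label{theorem:main}
Let $\mathcal X\to S$ be a smooth projective morphism with connected fibres,
where $S$ is a smooth connected quasi-projective variety. Let $X$ be its fibre
over a point of $S$ with values in a field $K\supset\C$. Suppose that
\begin{itemize}
\item the cycles defined over $K$ generate
$H^{\mathrm{even}}(X_{\overline K},\Z_p)$;
\item the diagonal of $X$ is not $p$-split.
\end{itemize}
Then no complex fibre of $\mathcal X\to S$ is ruled. If $p$ is odd, then no
complex fibre is birational to a conic bundle.
\end{theorem}

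There is no restriction on the dimension, the Picard number or the equations of
$X$. The field $K$ need not be algebraically closed, so the second condition
can come from something as simple as an anisotropic quadric. We use this to
prove two results.

\begin{theorem}\label{theorem:nodal}
Let $X\subset\PP^{n+1}$ be a nodal hypersurface of odd dimension $n\ge3$ and
degree $d\ge4$. Suppose that $X$ has at most $n+1$ nodes and that they are
linearly independent. Then $X$ is not ruled.
\end{theorem}

\begin{theorem}\label{theorem:ample}
Let $W$ be a smooth projective variety of even dimension $n+1\ge4$ such that
algebraic cycles generate $H^{\mathrm{even}}(W,\Z_{(p)})$. Let
$\mathcal L=pA+B$ be an ample divisor, where $A$ is very ample and $B$ is
effective. Suppose that
$$
\mathcal L\,\cap\colon H_{2i+2}(W,\Z_{(p)})\to H_{2i}(W,\Z_{(p)})
$$
is surjective for $2i<n$. Then no smooth member of $|\mathcal L|$ is ruled. If
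$p$ is odd, then none is birational to a conic bundle.
\end{theorem}

\begin{example}
Theorem~\ref{theorem:ample} applies to divisors of bidegree $(\alpha,\beta)$ in
$\PP^a\times\PP^b$ if $a+b\ge4$ is even and some prime
$p\le\min(\alpha,\beta)$ does not divide $\alpha\beta$. It also applies to
hypersurfaces of odd dimension and degree $d\ge3$ in a projective space, with
$p$ dividing $d-1$.
\end{example}

Theorem~\ref{theorem:main} also gives information when the Hodge structure is
trivial.

\begin{example}
Ottem \cite{Ot} found a rationally connected threefold $X$ with
$H^3(X,\Z)=0$ and no Chow decomposition of the diagonal. By Mboro \cite{Mb},
a rationally connected variety with $H^3(X,\Z)=0$ has such a decomposition as
soon as $\CH_0$ is universally supported on a surface. So the diagonal of $X$
is not $p$-split for some $p$. The even cohomology of $X$ is algebraic by
\cite{V1}. Hence every fibre of a family $\mathcal X\to S$ as above that
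contains $X$ is non-rational.
\end{example}

\begin{remark}
The first condition of Theorem~\ref{theorem:main} cannot be dropped. The
degeneration in Section~\ref{section:applications} shows that the diagonal of
the generic cubic surface is not $2$-split. Nor can the conclusion be
strengthened to stable non-rationality, since some smooth cubic threefolds are
stably rational \cite{TZ}. For the same reason the second condition cannot be
weakened to the absence of a decomposition of the diagonal: multiply cubic
threefolds by a projective space and use \cite{EGS}.
\end{remark}

Let us outline the proof. The curves of a ruling are singled out by local
conditions, namely by their contact with a base locus. These conditions form a
factorizable homology class on spaces of jets. Every obstruction to matching
this class with one defined over $K$ has even degree, so the first hypothesis
removes it. The second hypothesis makes the resulting count of curves over $K$
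divisible by $p$, whereas the ruling gives the count $1$. Multiple covers would
spoil this congruence in ordinary homology, so we count with a formal group law
of large height.

The idea that counts of curves through a point are birational in nature comes
from Hu, Li and Ruan \cite{HLR}. Curve counts were turned into obstructions to
rationality in \cite{KKPY}. We also borrow localization on spaces of polynomial
curves from \cite{Gi}, factorization of jet spaces from \cite{BD} and
\cite{KV}, the treatment of orbifold points by Morava $K$-theory from
\cite{AMS}, its use for anisotropic varieties from \cite{Vi}, and the
degeneration of generic hypersurfaces from \cite{CL}. Gromov--Witten invariants
and weak factorization are not used.

\section{The proof of Theorem~\ref{theorem:main}}\label{section:main}

Suppose that the fibre $X_0$ over $s_0\in S(\C)$ is ruled, or that $p$ is odd
and $X_0$ is birational to a conic bundle. In this section we derive a
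contradiction from three propositions, which are proved in
Sections~\ref{section:comparison}--\ref{section:pole}.

We may assume that $K=\C(S')$ for a variety $S'$ over $S$, and that $S$ is
affine. Only finitely many varieties over $K$ will occur. We spread them out
over an open subset of $S'$, and by their topology we mean that of their fibres
over one general point. Let $s_1\in S(\C)$ be the image of this point.

Embed $\mathcal X$ in $\PP(V)\times S$ with codimension $c\ge1$, and let $n$ be
the dimension of the fibres. Let $F=(F_1,\dots,F_r)$ be forms of one degree $d$
that generate the ideal sheaf of $\mathcal X$. We write $\widehat X\subset V$
for the affine cone over a fibre, and $\Mat$ for the space of $c\times r$
matrices. Put
$$
\Omega=\{(\xi,a)\in(\widehat X\setminus0)\times\Mat:
\ a\,dF_\xi\text{ is surjective}\}.
$$
If $(\xi,a)\in\Omega$, then the $c$ equations $aF=0$ define $\widehat X$ near
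$\xi$.

\subsection*{Jets}
A \emph{label} is a non-zero triple $\gamma=(k,l,\varepsilon)$ of non-negative
integers. Below we will fix integers $e_*$ and $N>de_*$ and a label
$\gamma_*=(k_*,l_*,1)$. Only labels $\gamma\le\gamma_*$ will matter. Those with
$\varepsilon=1$ are called \emph{marked}.

Let $\Div_\gamma$ be the space of triples $(T,T',T'')$ of effective divisors of
degrees $k,l,\varepsilon$ on the line $\A^1$ with coordinate $u$. Let $P$ be the
monic polynomial with divisor $T+T'+T''$. Let $A_\gamma$ be the smooth variety
of such triples together with
$$
x\in V\otimes\C[u]/(P^N),\qquad a\in\Mat\otimes\C[u]/(P^N),
$$
where $x$ vanishes to order at most $e_*$ at each root of $P$. We represent $x$
and $a$ by polynomials of degree less than $L=N\deg P$. For each fibre of
$\mathcal X\to S$, let
$$
J_\gamma=\{aF(x)\equiv0\bmod P^N\}\subset A_\gamma.
$$
The group $G=\mathrm{Aff}(\A^1)\times\Gm\times\Gm$ acts on these spaces by
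moving $u$, scaling $x$ and scaling $a$.

For a space $\mathcal Y_\gamma$ over $\Div_\gamma$, let
$\mathcal Y_\gamma^\Delta$ be the closed part where $P$ has only one root. For
a finite family $I=(\gamma_i)$ with sum $\gamma$, let
$\Div_I\subset\prod\Div_{\gamma_i}$ be the locus of pairwise disjoint supports.
The sum map $\Div_I\to\Div_\gamma$ is \'etale, and we put
$\mathcal Y_I=\mathcal Y_\gamma\times_{\Div_\gamma}\Div_I$. We call
$\mathcal Y$ a \emph{factorization space} if it comes with associative and
commutative $G$-isomorphisms
$$
\mathcal Y_I\cong\Bigl(\prod\mathcal Y_{\gamma_i}\Bigr)\Big|_{\Div_I}.
$$
Both $A$ and $J$ are factorization spaces by the Chinese remainder theorem.

When $\gamma$ is marked, we use translations to put the marked point $T''$ at
$u=0$. This replaces $G$ by its torus $G_0=\Gm^3$. We do the same with the root
of $P$ on $J_\gamma^\Delta$.

\subsection*{Homology}
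Let $\mathbf E$ be periodic complex cobordism localized at $p$. Its odd
homotopy groups vanish, and $\pi_0\mathbf E=\LL$ is the $p$-local Lazard ring.
For a $G$-variety $\mathcal Y$ with one-point compactification $\mathcal Y^+$,
let
$$
\HH(\mathcal Y)=(\mathbf E\wedge\mathcal Y^+)^{hG}
$$
be the spectrum of Borel equivariant Borel--Moore homology. We use the
following standard facts, which come from the six operations for sheaves of
spectra (see \cite{Vo}, \cite{HM}) and the $E_\infty$ Thom isomorphism (see
\cite{AB}).
\begin{itemize}
\item Proper push-forward, \'etale pull-back and exterior product make $\HH$ a
lax symmetric monoidal functor on correspondences. It satisfies descent for
local homeomorphisms and has localization sequences.
\item If $\mathcal Y$ is closed in a smooth $G$-variety, then $\HH(\mathcal Y)$
is the Borel cohomology of that variety with supports in $\mathcal Y$. This
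identification is symmetric monoidal and natural for \'etale maps.
\end{itemize}
In particular, a smooth $G$-variety $M$ proper over $\mathcal Y$ has a class
$[M]\in\pi_0\HH(\mathcal Y)$. We have $\pi_0\HH(\mathrm{pt})=\LL[[z,w,t]]$,
where $z,w,t$ are the Euler classes of the three basic characters of $G_0$. As
usual, $[i](z)$ is the $i$-series of the formal group law.

\begin{lemma}\label{lemma:transport}
Let $S^\circ\subset S(\C)$ be a contractible open set. The restriction from the
cohomology of $A_I\times S^\circ$ with supports in the family of the spaces
$J_I$ to any one fibre $\HH(J_I)$ is an equivalence.
\end{lemma}

\begin{proof}
Stratify by the multiplicities of the divisors and by the orders of $x$ and
$F(x)$ at each root of $P$. At one root, the jets $x$ with given orders form an
iterated affine bundle over one of three spaces: $V\setminus\widehat X$, or
$\widehat X\setminus0$, or the normal bundle of $\widehat X\setminus 0$ without
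its zero section. The matrices $a$ form a vector bundle over these jets. Hence
each stratum is smooth and topologically locally trivial over $S$. Now apply
the Thom isomorphism and the localization sequences.
\end{proof}

Fix such a set $S^\circ$ containing $s_0$ and $s_1$. The lemma identifies the
spectra $\HH(J_I)$ for $X_0$ and for $X$, compatibly with products and \'etale
pull-backs.

Let $\gamma$ be marked and $0\le e\le e_*$. Let $\TT\subset G_0$ be the copy of
$\Gm$ acting by
$$
\tau\cdot(T,T',x,a)=\bigl(\tau T,\ \tau T',\ \tau^ex(u/\tau),\ a(u/\tau)\bigr).
$$
At its fixed points in $A_\gamma$ the divisors are concentrated at $0$, the
matrix $a$ is constant, and $x=\xi u^e$. Thus $\Omega$ is an open subset of
$J_\gamma^\TT$. Restrict a class with supports in $J_\gamma$ to a small disc in
$A_\gamma^\TT$ transversal to $\Omega$, and divide by the Thom class. This
defines a map
$$
\rho_{e,\gamma}\colon\pi_0\HH(J_\gamma)\to\LL[[z]].
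$$
By connectedness it depends neither on the point of $\Omega$ nor on the point
of $S^\circ$.

\subsection*{Colours}
A \emph{colour} $\alpha$ is a label $\gamma_\alpha$ together with a smooth
$G$-variety $M_\alpha$ projective over $J^\Delta_{\gamma_\alpha}$. Fix a finite
set of colours. For a vector $\nn=(n_\alpha)$ of non-negative integers with
total label $\gamma=\sum n_\alpha\gamma_\alpha$, let
$\Col_\nn=\prod\mathrm{Sym}^{n_\alpha}\A^1$ be the space of coloured points. It
maps to $\Div_\gamma$ by giving multiplicities $\gamma_\alpha$ to a point of
colour $\alpha$. The disjoint unions $\Col_\gamma$ of the $\Col_\nn$ form a
factorization space.

\begin{lemma}\label{lemma:gluing}
For total labels $\gamma\le\gamma_*$ there are smooth $G$-varieties $M_\nn$,
projective over $J_\gamma\times_{\Div_\gamma}\Col_\nn$, that form a
factorization space over $J$ and over $\Col$. For one point of colour $\alpha$
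the variety is $M_\alpha$. The locus where all coloured points are distinct is
dense in $M_\nn$. If the colours are defined over $K$, then so are the $M_\nn$.
\end{lemma}

\begin{proof}
Use induction on the number of coloured points, and carry along linearized
relatively ample line bundles compatible with products. Away from
$\Col_\nn^\Delta$, the loci of disjoint supports in
$\Col_{\nn'}\times\Col_{\nn''}$ with $\nn'+\nn''=\nn$ form an \'etale cover.
Two splittings of a support have a common refinement, so the products
$M_{\nn'}\times M_{\nn''}$ carry a descent datum. It is effective because of
the line bundles.

Take an equivariant relative projective closure of the descended variety, and
resolve it equivariantly without changing the smooth locus. A power of the line
bundle extends to a relatively ample one. Replace the earlier line bundles by
the same power.
\end{proof}

For a marked colour $\alpha$, let $\langle\alpha\rangle$ be the collection of
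the classes $\sum_\nn[M_\nn]\in\pi_0\HH(J_\gamma)$, one for each marked
$\gamma$. Here $\nn$ runs over the vectors of total label $\gamma$ with
$n_\alpha=1$.

\subsection*{The colours of the conic bundle}
Choose a birational morphism $\sigma\colon Y\to X_0$ with $Y$ smooth and
projective, and a morphism $Y\to B$ to a projective variety with general fibre
$C\cong\PP^1$. Embed $Y$ by a very ample divisor plus a large multiple of an
ample divisor from $B$. Then all curves that are not contracted to points of
$B$ have degree greater than $\delta=\deg C$.

Write $\sigma^{-1}$ as a vector $f$ of forms of degree $m$ on $V$. Their common
zeros on $Y$ form a divisor $E=\sum m_iE_i$, and $\sigma$ is an isomorphism
away from $E$. Write $K_Y=\sigma^*K_{X_0}+\sum\kappa_iE_i$. By assumption there
is a prime divisor $\Lambda\not\subset E$ such that $\mu=\Lambda\cdot C$ is
prime to $p$. The general fibre $C$ meets $E_{\mathrm{red}}+\Lambda$
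transversally at smooth points.

Fix $\xi\in V$ over a general point of $\sigma(C)$, and then a general matrix
$a_0\in\Mat$. Let $\mathcal N$ be the normal bundle of $X_0$ in $\PP(V)$. Put
$$
e_*=\deg\sigma(C),\qquad k_*=E\cdot C,\qquad
l_*=cde_*-\deg\sigma^*\mathcal N|_C.
$$
Then $me_*-k_*=\delta$. By Bertini's theorem, the determinant of
$a_0\,dF\colon\mathcal N\to\mathcal O(d)^c$ has $l_*$ simple zeros on $C$. None
of them lies on $E$, on $\Lambda$ or at $[\xi]$. Take $N>de_*$ with
$N\ge2\kappa_i+4$ for all $i$ and $N\ge4$.

Consider the following subsets of the spaces $J^\Delta$ for $X_0$. We write
$u_0$ for the root of $P$ and put $v=u-u_0$.
\begin{itemize}
\item The set $\Gamma_i$ has label $(m_i,0,0)$, for each $i$ with
$E_i\cdot C>0$. Here $x$ extends to an arc in $\widehat X\setminus0$ whose lift
to $Y$ meets $E_i$ transversally at a smooth point of $E_{\mathrm{red}}$.
\item The set $\Gamma'$ has label $(0,1,0)$. Here $x(u_0)\ne0$ and
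$F(x)\equiv0\bmod v^{N-1}$, and the maximal minors of $a\,dF_x$ generate the
ideal $(v)$.
\item The set $\Gamma_\Lambda$ has label $(0,0,1)$. Here $x$ is a jet of
$\widehat X\setminus0$ centred over the smooth locus of $\Lambda\setminus E$.
\item The set $\Gamma_{j,\gamma}$ has label $\gamma$, for each marked $\gamma$
and $0\le j\le e_*$. Here $F(x)=0$ and $\ord x=j$.
\end{itemize}

\begin{lemma}\label{lemma:dimensions}
These sets are smooth and locally closed. Put $\omega=n+1+cr$. Then
$$
\dim\Gamma_i=\omega Nm_i-\kappa_i,\qquad\dim\Gamma'=\omega N+1,
$$
and $\Gamma_\Lambda$ has dimension $\omega N-1$ once $u_0=0$. Every tangent
vector to $\Gamma_i$ lifts to a jet of a vector field along the lifted arc in
$Y$.
\end{lemma}

\begin{proof}
The claims about $\Gamma_\Lambda$ and $\Gamma_{j,\gamma}$ are clear. For
$\Gamma_i$ we argue as in \cite{DL}. Put $L=Nm_i$ and
$b=\max(m_i,\kappa_i)$, so that $L\ge2b+2$. Put
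$\widehat Y=Y\times_{X_0}(\widehat X\setminus0)$. Fix $u_0$. The lift of $x$
modulo $v^{L-b}$ is a regular function of $x$, because it is given by
$f(x)/v^{m_i}$. Conversely, take a transversal jet of $\widehat Y$ modulo
$v^{L-b}$. The images of its extensions modulo $v^L$ form an affine space under
the image of $d\sigma$ on $v^{L-b}T_{\widehat Y}/v^LT_{\widehat Y}$. This image
has dimension $(n+1)b-\kappa_i$. Hence $\Gamma_i$ is an affine bundle over a
smooth variety of transversal jets, and the transversal jets modulo $v^L$ map
smoothly onto it. The claims about $\Gamma_i$ follow.

For $\Gamma'$ write $F=\Psi\nu$, where $\nu$ is a column of $c$ local equations
of $\widehat X$. The conditions say that $\det(a\Psi(x))$ has a simple zero at
$u_0$, and that $\nu(x)$ is $v^{N-1}$ times a vector in the one-dimensional
kernel of $a\Psi(x)$ at $u_0$. Thus one parameter is lost in $a$, one is gained
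in $x$, and one is the point $u_0$.
\end{proof}

Turn each of these sets into a colour by taking an equivariant resolution of
its closure that is an isomorphism over the set. Put
$$
b=\langle\Gamma_\Lambda\rangle,\qquad
\beta_{j,\gamma}=\langle\Gamma_{j,\gamma}\rangle,\qquad
\wt(j,\gamma)=mj-k\quad\text{for }\gamma=(k,l,1).
$$
Note that $\wt(e_*,\gamma_*)=\delta$.

\subsection*{The contradiction}
Choose finitely many subvarieties of $X$ of positive codimension, defined over
$K$, whose classes together with $1$ generate
$H^{\mathrm{even}}(X,\Z_{(p)})$. Let $D$ be their union.

\begin{definition}
Let $\gamma$ be marked, and let $M$ be a smooth $G$-variety over $K$ that is
projective over $J_\gamma$. At a point of $M$, let $\xi(x)$ be the lowest
non-zero coefficient of $x$ at $u=0$. We call $M$ \emph{good} if at each
generic point of $M$ either $(\xi(x),a(0))\notin\Omega$ or $[\xi(x)]\in D$.
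\end{definition}

\begin{proposition}\label{proposition:comparison}
There are series $\lambda_{j,\gamma}\in\LL[[z,t]]$ such that every component of
$b-\sum\lambda_{j,\gamma}\beta_{j,\gamma}$ is a finite $\LL[[z,w,t]]$-linear
combination of classes of good varieties.
\end{proposition}

Let $\varphi_q\colon\LL\to\mathbb F_p$ classify the Honda formal group law of
height $q$. This law is additive modulo terms of degree $p^q$. So $\varphi_q$
kills the elements of $\LL$ of dimension $i$ for $0<i<p^q-1$. Since the height
is finite, $\varphi_q([i](z))\ne0$ for $i\ne0$.

\begin{proposition}\label{proposition:vanishing}
If $M$ is good, then $\varphi_q(\rho_{e,\gamma}[M])=0$ for all $e\le e_*$ and
all large $q$.
\end{proposition}

\begin{proposition}\label{proposition:pole}
The following assertions hold.
\begin{enumerate}
\item The series $\rho_{e,\gamma}(\beta_{e,\gamma})$ is a product of series
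$[i](z)$ with $i\ne0$.
\item If $(j,\gamma')\ne(e,\gamma)$ and $\wt(j,\gamma')\ge\wt(e,\gamma)$, then
$\rho_{e,\gamma}(\beta_{j,\gamma'})=0$.
\item If $\wt(e,\gamma)<\delta$, then $\rho_{e,\gamma}(b)=0$.
\item For $(e,\gamma)=(e_*,\gamma_*)$ we have
$z\,\rho_{e,\gamma}(b)\in(\mu+z\LL[[z]])\,\rho_{e,\gamma}(\beta_{e,\gamma})$.
\end{enumerate}
\end{proposition}

Take $q$ large. Put $\bar\rho=\varphi_q\circ\rho$ and
$\bar\lambda_{j,\gamma}=\varphi_q(\lambda_{j,\gamma}(z,0))\in\mathbb F_p[[z]]$.
Propositions~\ref{proposition:comparison} and \ref{proposition:vanishing} give
$$
\bar\rho_{e,\gamma}(b)=\sum_{j,\gamma'}\bar\lambda_{j,\gamma'}\,
\bar\rho_{e,\gamma}(\beta_{j,\gamma'})
$$
for all $(e,\gamma)$. By (1), (2), (3) and induction on the weight,
$\bar\lambda_{e,\gamma}=0$ whenever $\wt(e,\gamma)<\delta$. So only one term is
left in the equation for $(e_*,\gamma_*)$. By (1) and (4),
$$
z\,\bar\lambda_{e_*,\gamma_*}\in\mu+z\,\mathbb F_p[[z]].
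$$
This is impossible, because $p$ does not divide $\mu$. Thus
Theorem~\ref{theorem:main} follows from the three propositions.

\section{The proof of Proposition~\ref{proposition:comparison}}
\label{section:comparison}

We begin with jets at one point. This is the only place where we use the
hypothesis on cohomology.

\begin{lemma}\label{lemma:generation}
The $\LL[[z,t]]$-module $\pi_0\HH(J_\gamma^\Delta)$ is generated by the classes
of finitely many colours defined over $K$. If $\gamma$ is marked, it is
generated by the classes of finitely many good colours and of the colours
$\Gamma_{j,\gamma}$.
\end{lemma}

\begin{proof}
By the Atiyah--Hirzebruch spectral sequence, $\mathbf E^0(X)$ is generated over
$\LL$ by $1$ and by resolutions of the subvarieties chosen to define $D$.

Put $R=\C[u]/(u^L)$. For $0\le i\le L$, let $V_i\subset V\otimes R$ be the set
of $x$ with $\ord x\le e_*$ and $F(x)\equiv0\bmod u^i$. Its stratum $\ord x=j$
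is an iterated affine bundle over $V\setminus0$ if $i\le dj$, and over
$\widehat X\setminus0$ otherwise. So $\pi_0\HH$ of this stratum is
$\mathbf E^0(\PP(V))[[z,t]]$ or $\mathbf E^0(X)[[z,t]]$. Pull back linear
subspaces, or the generators of $\mathbf E^0(X)$, to the strata. Complete them
to smooth $G_0$-varieties projective over $V_i$. The localization sequences
show that these varieties, which are defined over $K$, generate
$\pi_0\HH(V_i)$.

Let $J_i\subset J_\gamma^\Delta$ be the part lying over $V_i$. It is the zero
locus in $V_i\times(\Mat\otimes R)$ of the section $aF(x)/u^i$ of the bundle
with fibre $(R/u^{L-i})^c$. For $i<L$, the Euler class with supports of this
section gives a map of localization sequences
$$
\begin{array}{ccccc}
\HH(V_{i+1})&\to&\HH(V_i)&\to&\HH(V_i\setminus V_{i+1})\\
\downarrow&&\downarrow&&\downarrow\\
\HH(J_{i+1})&\to&\HH(J_i)&\to&\HH(J_i\setminus J_{i+1}).
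\end{array}
$$
The right arrow is an equivalence, because over $V_i\setminus V_{i+1}$ the
section is a surjective linear function of $a$.

The left arrow is injective on homotopy groups. Indeed, its composition with
the push-forward to $V_{i+1}\times(\Mat\otimes R)$ is multiplication by a
product of Euler classes of characters. Each character has weight one on the
last factor of $G_0$, and this factor acts trivially on $V_{i+1}$. After
changing the splitting of $G_0$, such an Euler class becomes the variable of a
module of power series.

Take a class in $\pi_0\HH(J_i)$ and restrict it to $J_i\setminus J_{i+1}$. By
the injectivity, the corresponding class on $V_i\setminus V_{i+1}$ has zero
boundary, so it extends to $V_i$. Hence the restriction is a combination of
classes of smooth varieties over $K$. Complete these over $J_i$ and subtract.
What remains comes from $J_{i+1}$. For marked $\gamma$ the varieties that we
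subtracted are good, because $(\xi(x),a(0))\in\Omega$ and $aF(x)=0$ imply
$F(x)=0$.

We are left with $J_L=V_L\times(\Mat\otimes R)$. Its generators that come from
subvarieties of $D$ are good. The remaining generator for the stratum
$\ord x=j$ can be replaced by any class supported on $\ord x\ge j$ that
restricts to the fundamental class of this stratum. The class of the colour
$\Gamma_{j,\gamma}$ has this property, and the identification of
Lemma~\ref{lemma:transport} respects the strata.
\end{proof}

Let $\Pi$ be the category of non-empty finite families of labels, whose
morphisms are the surjections that add up labels. It is a non-unital symmetric
monoidal category under disjoint union. Let $\Sigma$ be a set of labels
$\le\gamma_*$ that is closed under passing to smaller labels, and let
$\mathcal Y$ be a factorization space. Consider the presheaf on $\Pi$ that
sends $I$ to $\HH(\mathcal Y_I)$ if the total label of $I$ lies in $\Sigma$,
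and to $0$ otherwise. It is lax symmetric monoidal, so it is a non-unital
$E_\infty$-algebra for Day convolution. So is the constant presheaf
$\mathcal R$ whose value is the sphere spectrum.

Let $\Fact_\Sigma(\mathcal Y)$ be the space of algebra maps from $\mathcal R$
to the former presheaf. A point of this space is a collection of classes on the
$\mathcal Y_\gamma$, coherently identified with products where the supports are
disjoint.

\begin{lemma}\label{lemma:obstruction}
Let $\gamma$ be maximal in $\Sigma$. Each homotopy fibre of
$\Fact_\Sigma(\mathcal Y)\to\Fact_{\Sigma\setminus\gamma}(\mathcal Y)$ is empty
or a torsor under $\Omega^\infty\HH(\mathcal Y_\gamma^\Delta)$. It is non-empty
if $\pi_{-1}\HH(\mathcal Y_\gamma^\Delta)=0$.
\end{lemma}

\begin{proof}
The part of $\mathcal R$ of total label $\gamma$ is represented by the
one-element family $(\gamma)$. Consider the algebra freely generated by the
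truncation of $\mathcal R$ to $\Sigma\setminus\gamma$. By the formula for
operadic Kan extensions \cite[\S3.1.3]{Lu}, its part of total label $\gamma$ is
the colimit of the presheaves represented by the families $I$ with sum $\gamma$
and $|I|\ge2$. Products with a factor of label $\gamma$ lie outside $\Sigma$.
Hence extending an algebra map from $\Sigma\setminus\gamma$ to $\Sigma$ amounts
to lifting a given point along
$$
\Omega^\infty\HH(\mathcal Y_\gamma)\to
\lim_{|I|\ge2}\Omega^\infty\HH(\mathcal Y_I).
$$
The points of the spaces $\Div_I$ over a given divisor form a category
equivalent to the poset of non-trivial partitions of its support. If the
support has at least two points, this poset has a finest element and is
contractible. Otherwise it is empty. By descent, the limit is
$\Omega^\infty\HH(\mathcal Y_\gamma\setminus\mathcal Y_\gamma^\Delta)$. Now use
the localization sequence.
\end{proof}

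For any set of colours, Lemma~\ref{lemma:gluing} gives a diagram
$\Col\leftarrow M\to J$. The varieties $\Col$ and $M$ are smooth. Pull-back in
cohomology followed by proper push-forward is therefore a map of algebras,
compatible with the localization sequences. In particular it gives a map
$$
\Fact_\Sigma(\Col)\to\Fact_\Sigma(J).
$$
Both $\Col_\nn$ and $\Col_\nn^\Delta$ are affine spaces. So for each of them
$\pi_0\HH=\LL[[z,w,t]]$ and $\pi_{-1}\HH=0$.

Let $\Sigma_0$ be the set of unmarked labels. For the unmarked colours
$\Gamma_i$ and $\Gamma'$, the cohomology class $1$ is a point of
$\Fact_{\Sigma_0}(\Col)$. Let $\mathbf c\in\Fact_{\Sigma_0}(J)$ be its image.
Let $\Col^K$ be the space of coloured points for another set of colours,
supplied by Lemma~\ref{lemma:generation}: the generators over $K$ for unmarked
labels, and the good generators for marked labels.

\begin{lemma}\label{lemma:background}
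There is a point $\theta\in\Fact_{\Sigma_0}(\Col^K)$ whose image in
$\Fact_{\Sigma_0}(J)$ is joined to $\mathbf c$ by a path.
\end{lemma}

\begin{proof}
Add one label $\gamma$ at a time. By Lemma~\ref{lemma:obstruction}, the point
$\theta$ constructed so far extends to $\gamma$. Transport the image of an
extension along the path constructed so far. It then lies in the same fibre as
$\mathbf c$, and their difference is an element of $\pi_0\HH(J_\gamma^\Delta)$.
By Lemma~\ref{lemma:generation} this element comes from
$\pi_0\HH((\Col^K_\gamma)^\Delta)$. Alter the extension by a preimage.
\end{proof}

Through $\mathbf c$, the marked part of the algebra of $J$ becomes a module over
the unmarked part of $\mathcal R$. Let $\Ins(J,\mathbf c)$ be the spectrum of
module maps to it from the marked part of $\mathcal R$. This is a module over
$\HH(\mathrm{pt})$. An element of its $\pi_0$ has a component in
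$\pi_0\HH(J_\gamma)$ for every marked $\gamma$. Choose a total order on the
marked labels that refines the partial order. The proof of
Lemma~\ref{lemma:obstruction}, applied to modules, gives a finite decreasing
filtration of $\Ins(J,\mathbf c)$ with graded pieces $\HH(J_\gamma^\Delta)$.
The same applies to $\Ins(\Col^K,\theta)$. Lemma~\ref{lemma:background} gives a
filtered map
$$
\Ins(\Col^K,\theta)\to\Ins(J,\mathbf c).
$$

The collections $b$ and $\beta_{j,\gamma}$ come from elements of
$\pi_0\Ins(J,\mathbf c)$. These are the images of the class $1$ on the spaces
$\Col_\nn$ that contain the given marked colour. The element $\beta_{j,\gamma}$
lies in the step $\gamma$ of the filtration, and its leading term is the class
of the colour $\Gamma_{j,\gamma}$.

Let $\alpha$ be a good colour. The graded pieces of $\Ins(\Col^K,\theta)$ have
no $\pi_{-1}$. So the class $1$ on the one-point space of colour $\alpha$ is
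the leading term of an element of this spectrum. Its image $g_\alpha$ in
$\pi_0\Ins(J,\mathbf c)$ has leading term $[M_\alpha]$. Every component of
$g_\alpha$ is an $\LL[[z,w,t]]$-combination of classes $[M_\nn]$ with
$n_\alpha=1$. These varieties are good, since each of their generic points has
the same jet at $0$ as a generic point of $M_\alpha$.

By Lemma~\ref{lemma:generation}, the leading terms of the $\beta_{j,\gamma}$
and the $g_\alpha$ generate $\pi_0$ of each graded piece. Hence these elements
generate $\pi_0\Ins(J,\mathbf c)$ over $\LL[[z,t]]$. Expressing $b$ through
them proves Proposition~\ref{proposition:comparison}.

\section{The proof of Proposition~\ref{proposition:vanishing}}
\label{section:vanishing}

Let $\mathcal O$ be a discrete valuation ring that contains the ground field,
with valuation $v$ and uniformizer $\pi$. Reduction modulo $\pi$ is denoted by
a bar. For a vector polynomial $y=\sum y_iu^i$ over $\mathcal O$ and a real
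number $s>0$, put
$$
v_s(y)=\min_i\,(v(y_i)+si),\qquad
\ini_s(y)=\sum\overline{\pi^{-v(y_i)}y_i}\;u^i,
$$
where the sum runs over the indices at which the minimum is attained.

\begin{lemma}\label{lemma:newton}
Let $y\in V\otimes\mathcal O[u]$ and $a\in\Mat\otimes\mathcal O[u]$. Suppose
that $aF(y)\equiv0\bmod u^N$ and $\ord\bar y\le e_*$. Then
$\bar a(0)F(\ini_s y)=0$ for all $s$. As $s$ grows, the curves in $\PP(V)$
given by the polynomials $\ini_s y$ form a chain from $[\xi(\bar y)]$ to the
specialization of $[\xi(y)]$.
\end{lemma}

\begin{proof}
We have $v_s(y)\le e_*s$, so $v_s(aF(y))\ge Ns>d\,v_s(y)$. Therefore the terms
of $aF(y)$ of weight $d\,v_s(y)$ cancel, which is the first claim. For small
$s$ the polynomial $\ini_sy$ is the lowest term of $\bar y$, and for large $s$
it comes from the lowest term of $y$. In between, the edges of the Newton
polygon give curves. The value of each at $u=0$ is the value of the next at
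$u=\infty$.
\end{proof}

Let $M$ be good. The morphism $M^\TT\to J_\gamma^\TT$ is projective. Let $Z$ be
its fibre over the generic point of $\Omega$. This is a smooth projective
scheme over the field $K(\Omega)$.

\begin{lemma}\label{lemma:anisotropic}
The degree of every closed point of $Z$ is divisible by $p$.
\end{lemma}

\begin{proof}
Put $K'=K(\Mat)$, and let $\mathbf a\in\Mat(K')$ be the generic matrix. Let
$M'$ be the generic fibre of the map $a(0)\colon M\to\Mat$. It is smooth over
$K'$. Let $X'\subset\PP(V)_{K'}$ be given by $\mathbf aF=0$. The points of
$X\setminus D$ at which $\mathbf a\,dF$ is surjective form an open subset
$U\subset X'$.

A scheme point $y\in M'$ gives a point $[\xi(x)]$ of $X'$ over the residue field
$K'(y)$. Let $\zeta(y)$ be the restriction of its class to
$\CH_0(U_{K'(y)})$. Since $M$ is good, $\zeta$ vanishes at the generic points.
By Lemma~\ref{lemma:newton}, it commutes with the specialization of Chow groups
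along discrete valuation rings \cite[\S20.3]{Fu}. A regular system of
parameters at $y$ gives a chain of such specializations from a generic point to
$y$, ending with the residue field $K'(y)$. Hence $\zeta(y)=0$ for all $y$.

Let $y$ be a closed point of $Z$ of degree $\nu$. Then $[\xi(x)]$ is the generic
point $\eta$ of $X$. Taking the norm, we get $\nu[\eta]=0$ in
$\CH_0(U_{K(\Omega)})$. The field $K(\Omega)$ is purely transcendental over
$K(X)$. Give its variables general complex values. Then $\nu[\eta]=0$ in
$\CH_0((U_0)_{K(X)})$ for some dense open subset $U_0\subset X$. By the
localization sequence, $\nu\Delta_X$ is a sum of two cycles, one not dominating
the first factor and one not dominating the second. The diagonal of $X$ is not
$p$-split, so $p$ divides $\nu$.
\end{proof}

Let $\mathcal N_A$ and $\mathcal N_M$ be the normal bundles of the fixed loci
in $A_\gamma$ and $M$. After inverting the series $[i](z)$ with $i\ne0$, the
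fixed point formula gives
$$
\rho_{e,\gamma}[M]=\int_Z\frac{e(\mathcal N_A)}{e(\mathcal N_M)}.
$$
Here the integral is taken over a general complex fibre of
$M^\TT$ over $\Omega$, and $\mathcal N_A$ is constant on it. The right side is a
finite linear combination, with coefficients in $\LL[[z]][[i](z)^{-1}]$, of
integrals of monomials in the Chern classes of the weight subbundles of
$\mathcal N_M$.

Each of these integrals is a sum of elements of $\LL$ of dimension at most
$\dim Z$. Its part of dimension zero is an ordinary Chern number. This is the
degree of a zero-cycle on $Z$, so it is divisible by $p$ by
Lemma~\ref{lemma:anisotropic}. The other parts are killed by $\varphi_q$ when
$p^q-1>\dim Z$. Finally, $\varphi_q$ extends to a homomorphism from the ring of
coefficients to $\mathbb F_p((z))$. This proves
Proposition~\ref{proposition:vanishing}.

\section{The proof of Proposition~\ref{proposition:pole}}\label{section:pole}

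In this section we work with $X_0$ and the colours of the conic bundle. We
compute $\rho_{e,\gamma}$ at the fixed point $o$ where $x=\xi u^e$ and $a=a_0$.

Let $\Theta=\Gamma_{e,\gamma}$. Near $o$, the class $\beta_{e,\gamma}$ is the
fundamental class of the smooth variety $\Theta$, and $\Theta^\TT=\Omega$. So
$\rho_{e,\gamma}(\beta_{e,\gamma})$ is the Euler class of the moving part of
the normal space to $\Theta$ in $A_\gamma$. This proves (1).

Consider a variety $M_\nn$ with a marked colour. Put $j=0$ if this colour is
$\Gamma_\Lambda$, and otherwise let it be $\Gamma_{j,\gamma'}$. Call all
coloured points \emph{active}, except for a point of colour
$\Gamma_{j,\gamma'}$. Let $P_1$ be the product of the factors $(u-u_0)^{m_i}$
over all points $u_0$ of the colours $\Gamma_i$. On $M_\nn$, both
$$
y=x/u^j\qquad\text{and}\qquad h=f(y)/P_1
$$
are vector polynomials, because this is true where the coloured points are
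distinct.

\begin{lemma}\label{lemma:bubble}
Suppose that $a=a_0$ and $x=g(u)\xi$ at a point of $M_\nn$, where $g$ is a
monic polynomial of degree at most $e_*$. Then $h$ vanishes to order at least
$\delta$ at each active point.
\end{lemma}

\begin{proof}
Take a germ of a curve in $M_\nn$ through the given point, at whose generic
point the coloured points are distinct. After a base change, the chosen active
point is the reduction of an active point $u_0\in\mathcal O=\C[[\pi]]$. The
polynomial $aF(y)$ is divisible by $(u-u_0)^N$. Apply Lemma~\ref{lemma:newton}
in the coordinate $u-u_0$.

The chain starts at $[\xi]$ and ends at the specialization of $[y(u_0)]$.
According to the colour of $u_0$, this last point lies in $\sigma(E)$, or in
$\sigma(\Lambda)$, or in the locus where $a_0\,dF$ is not surjective. So it
differs from $[\xi]$. Let $\ini_sy$ be the first non-constant curve of the
chain. It passes through $[\xi]$ and satisfies $a_0F=0$, so it lies on $X_0$.
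Since $f(\xi)\ne0$, we have
$$
f(\ini_sy)=\ini_s(P_1)\,\ini_s(h).
$$
Thus $\ini_s(h)$ parametrizes a curve in $Y$ through the point $[\xi]\in C$, and
therefore $\deg\ini_s(h)\ge\delta$. On the other hand, $\deg\ini_s(h)$ is at
most the order of $\bar h$ at $\bar u_0$.
\end{proof}

Suppose that $o$ lies in the image of $M_\nn$. If the marked colour is
$\Gamma_\Lambda$, then $h=u^{\wt(e,\gamma)}f(\xi)$, and
Lemma~\ref{lemma:bubble} gives $\wt(e,\gamma)\ge\delta$. This proves (3).

If the marked colour is $\Gamma_{j,\gamma'}$, then $j\le e$ and
$h=u^{\wt(e,\gamma)-\wt(j,\gamma')}f(\xi)$. When $\gamma'\ne\gamma$ there is an
active point, so the exponent is positive. When $\gamma'=\gamma$ the exponent
is $m(e-j)$. This proves (2).

From now on $(e,\gamma)=(e_*,\gamma_*)$. Choose a complement $V'\subset V$ to
the tangent space of $\widehat X$ at $\xi$. Let $\Phi\subset A_\gamma$ consist
of the points with arbitrary divisors $T$, $T'$, with $a=a_0$, and with
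$$
x=\xi u^e+\sum_{i<e}x_iu^i+\sum_{e\le i<L-(d-1)e}x'_iu^i,
\qquad x_i\in V,\quad x'_i\in V'.
$$
Near $o$ the variety $\Theta$ is given by $x=u^ey$ and
$a_0F(y)\equiv0\bmod u^{L-de}$, with all divisors at $0$. So the $\TT$-stable
subvariety $\Phi$ meets $\Theta$ transversally at $o$, and its codimension is
\begin{equation}\label{equation:theta}
\dim\Theta=\omega L-e(\dim V-cd).
\end{equation}
Let $\Phi^+\subset\Phi$ be the affine space where all $x_i'$ vanish. The group
$\TT$ contracts it to $o$. Put $Q=J_\gamma\cap\Phi^+$.

\begin{lemma}\label{lemma:slice}
The scheme $Q$ is open and closed in $J_\gamma\cap\Phi$. It is defined in
$\Phi^+$ by the polynomial identity $a_0F(x)=0$.
\end{lemma}

\begin{proof}
On $\Phi^+$ we have $\deg F(x)<de<L$, which gives the second claim. Consider
the coefficients of $u^{de},\dots,u^{L-1}$ in the remainder of $a_0F(x)$ modulo
$P^N$. They vanish on $\Phi^+$. Their Jacobian matrix with respect to the
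$x_i'$ is invertible at $o$, and hence along all of $\Phi^+$ by equivariance.
So $\Phi^+$ is open and closed in their zero scheme.
\end{proof}

In particular, every point of $Q$ gives a map from $\PP^1$ to $X_0$ that sends
$\infty$ to $[\xi]$. Let $Q_b$ be the intersection of $Q$ with the images of
the varieties $M_\nn$ that occur in $b$.

\begin{lemma}\label{lemma:orbits}
The set $Q_b$ consists of $o$ and of $\mu$ free $\TT$-orbits. Near these orbits
$b$ is the fundamental class of a smooth subvariety $\Gamma\subset A_\gamma$
that meets $\Phi$ transversally.
\end{lemma}

\begin{proof}
At a point of $Q_b$ the polynomial $h$ has degree $\delta$. Suppose first that
$x=g\xi$. The marked point $0$ is active, so $h=u^\delta f(\xi)$ by
Lemma~\ref{lemma:bubble}. The same lemma shows that there are no active points
away from $0$. Then $g^m=P_1u^\delta$ is a power of $u$, and our point is $o$.

Otherwise $h$ parametrizes a curve of degree at most $\delta$ in $Y$ through
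$[\xi]$. So $h$ has no zeros and is an isomorphism from $\PP^1$ to $C$. Since
$\deg\sigma(C)=e$, the polynomial $x$ has no zeros either, and $T$ is the
pull-back of $E$. The maximal minors of $a_0\,dF_x$ vanish on $T'$. Comparing
degrees, we see that $T'$ is the divisor of their common zeros. Also
$[h(0)]\in\Lambda$, since this holds on a dense subset of $M_\nn$. Thus the
point is determined by an isomorphism $\PP^1\to C$ that sends $\infty$ to
$[\xi]$ and $0$ into $\Lambda$. These isomorphisms form $\mu$ free orbits.

Let us find the points of the varieties $M_\nn$ over such a point. If $u_0$ has
colour $\Gamma_i$, then $[h(u_0)]\in E_i$ by continuity. The curve $C$ is
transversal to $E_{\mathrm{red}}$, so each point of $T$ carries exactly one
coloured point, whose colour is determined. Hence all coloured points are
distinct. The jets at them lie in the sets $\Gamma_i$, $\Gamma'$ and
$\Gamma_\Lambda$, over which our resolutions are isomorphisms. Therefore all
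$\mu$ orbits occur, and near them $b=[\Gamma]$, where $\Gamma$ is locally a
product of these sets. By Lemma~\ref{lemma:dimensions},
$$
\dim\Gamma=\omega L-\sum\kappa_i(E_i\cdot C)+l_*-1.
$$
We have $\deg\sigma^*\mathcal N|_C=e\dim V+\sigma^*K_{X_0}\cdot C$. Together
with \eqref{equation:theta} this gives
$$
\dim\Gamma-\dim\Theta=-K_Y\cdot C-1=1.
$$

It remains to show that the tangent spaces of $\Gamma$ and $\Phi$ meet in a
line. By Lemma~\ref{lemma:slice}, a common tangent vector has $\deg\dot x<e$
and defines a section of $\sigma^*T_{X_0}|_C$ that vanishes at $\infty$. This
section determines $\dot x$, and $\dot x$ determines the motion of the coloured
points. By Lemma~\ref{lemma:dimensions} the section lifts to
$T_Y|_C=\mathcal O(2)\oplus\mathcal O^{n-1}$, and it is tangent to $\Lambda$ at
$0$. Such sections form a line.
\end{proof}

Given a class $\alpha\in\pi_0\HH(J_\gamma)$, pull it back to $\Phi$ and keep
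the part supported on $Q$. Its push-forward to the affine space $\Phi^+$ is an
element $\alpha^+\in\LL[[z]]$. The disc that defines $\rho_{e,\gamma}$ can be
taken in the direction of $x_e'$. Therefore
$\rho_{e,\gamma}(\alpha)=\chi\,\alpha^+$, where $\chi$ is the Euler class of the
directions $x_i'$ with $i>e$.

We have $\beta_{e,\gamma}^+=[o]$. Each of the $\mu$ orbits extends to a proper
equivariant map $\A^1\to\Phi^+$, where $\TT$ acts on $\A^1$ with weight one.
The class of such a map satisfies $z[\A^1]=[o]$. By Lemma~\ref{lemma:orbits}
and the localization sequence for $o\in Q_b$, the class $b^+$ is the sum of
these $\mu$ classes and of an element of $\LL[[z]]\cdot[o]$. Hence
$$
z\,b^+\in(\mu+z\LL[[z]])\,\beta_{e,\gamma}^+.
$$
This proves (4), and completes the proof of Theorem~\ref{theorem:main}.

\section{The proof of Theorems~\ref{theorem:nodal} and \ref{theorem:ample}}
\label{section:applications}

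In both cases we check the second condition of Theorem~\ref{theorem:main} by a
degeneration.

\begin{lemma}\label{lemma:specialization}
Consider a flat projective scheme over $\Bbbk[[t]]$ whose generic fibre is a
variety with $p$-split diagonal. Let $Q$ be a smooth geometrically irreducible
component of the special fibre that has multiplicity one. Then the diagonal of
$Q$ is $p$-split.
\end{lemma}

\begin{proof}
Specialize the relation $\nu\Delta=Z_1+Z_2$. Let $Q^\circ\subset Q$ be the
complement of the other components and of the closure of $D$. Then $Q^\circ$ is
dense in $Q$, and $\nu\Delta=0$ on $Q^\circ\times Q^\circ$. Apply the
localization sequence.
\end{proof}

We first prove Theorem~\ref{theorem:ample}. Let $S\subset|\mathcal L|$ be the
set of smooth members, which we may assume non-empty. Let $Q$ be the generic
member of $|pA|$, defined over $\Bbbk=\C(|pA|)$. The pencil spanned by $Q+B$
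and a smooth member gives a smooth divisor $X$ over $K=\Bbbk((t))$ that
specializes to $Q+B$.

By the Lefschetz theorem, $H^{2i}(X)=H^{2i}(W)$ and $H_{2i}(X)=H_{2i}(W)$ for
$2i<n$. Since $n$ is odd, the hypotheses show that restrictions of cycles on
$W$ generate $H^{\mathrm{even}}(X_{\overline K},\Z_p)$.

Members of $|pA|$ with two distinct points form a projective bundle over
$(W\times W)\setminus\Delta_W$. So $\CH_n(Q\times Q)$ is generated by
$\Delta_Q$ and by restrictions of cycles on $W\times W$. The degree of such a
restriction over either factor is an intersection number with $pA$. Hence the
two degrees of any $n$-cycle on $Q\times Q$ are congruent modulo $p$. In a
relation $\nu\Delta_Q=Z_1+Z_2$ the cycle $Z_2$ has degrees $\nu$ and $0$. Thus
the diagonal of $Q$ is not $p$-split. Lemma~\ref{lemma:specialization} and
Theorem~\ref{theorem:main} now give Theorem~\ref{theorem:ample}.

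We turn to Theorem~\ref{theorem:nodal} and take $p=2$. Choose coordinates
$x_0,\dots,x_{n+1}$ such that the nodes are the coordinate points
$P_1,\dots,P_k$. They lie in the hyperplane $x_0=0$. Let $S$ be the set of
hypersurfaces of degree $d$ that have nodes at these points and no other
singularities. It is open in a linear system. Blowing up the nodes gives a
smooth projective family over $S$. Let $\Lambda$ be a general linear subspace
of dimension $(n-1)/2$ in the hyperplane $x_0=0$. It misses the points $P_i$
and the lines joining them.

\begin{lemma}
Some hypersurface $F_0=0$ in $S$ contains $\Lambda$.
\end{lemma}

\begin{proof}
Consider the forms of degree $d$ that vanish on $\Lambda$ and are singular at
all $P_i$. They include the products $\ell F'$, where $\ell$ is a linear form
vanishing on $\Lambda$ and $F'$ is singular at all $P_i$. Since $d-1\ge3$, the
forms $F'$ have no common zeros outside the points $P_i$ and the lines joining
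them. They also include $\ell x_i^{d-2}x_j$ with $\ell(P_i)=0$ and
$\ell(P_j)\ne0$. So the base locus consists of $\Lambda$ and the points $P_i$.

A general sum $\sum\ell_\alpha F'_\alpha$ over a basis of the forms $\ell$ is
smooth along $\Lambda$, because $(n+3)/2$ general forms $F'_\alpha$ have no
common zero there. Finally, let $q$ be the second elementary symmetric function
of the coordinates other than $x_i$. If $\ell(P_i)\ne0$, then
$\ell x_i^{d-3}q$ belongs to our system and has a node at $P_i$. Now apply
Bertini's theorem.
\end{proof}

Put $\Bbbk=\C((t_1))\cdots((t_{n+1}))$. Choose a basis
$\ell_0,\dots,\ell_{n+1}$ of complex linear forms with $\ell_0(P_i)\ne0$ for
all $i$, and put
$$
g=\ell_0^2+t_1\ell_1^2+\dots+t_{n+1}\ell_{n+1}^2.
$$
Over $K=\Bbbk((t))$, the equation
$$
x_0^{d-2}g+t^2F_0=0
$$
defines a hypersurface $X$ that is a $K$-point of $S$ and contains $\Lambda$.
Let $\widetilde X$ be the blow-up of its nodes.

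\begin{lemma}
Cycles over $K$ generate the even cohomology of $\widetilde X_{\overline K}$.
\end{lemma}

\begin{proof}
We first check that the exceptional quadrics are split. Let $q_i$ be the
quadratic part of $F_0$ at $P_i$. For $d\ge5$ the quadric over $P_i$ is
$q_i=0$, which is defined over $\C$. For $d=4$ it is
$g(P_i)x_0^2+t^2q_i=0$. If $q_i$ is degenerate on $x_0=0$, then this hyperplane
contains a maximal isotropic subspace. Otherwise the form is equivalent to the
sum of a complex form and the rank one form with coefficient
$g(P_i)+\lambda t^2$ for some $\lambda\in\C$. This coefficient is a square in
$K$, so the quadric is again split.

It is now enough to generate the even homology of $X$, and by the Lefschetz
principle we may argue topologically. For $2i<n$ the group $H_{2i}(X)$ is
generated by a linear subspace of $\Lambda$. For $2i>n+1$ it is generated by a
linear section, as one sees from the vanishing cycle sequence of a smoothing.
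The same sequence shows that $H_{n+1}(X)$ modulo a linear section is free of
rank $b_{n+1}(X)-1$. By \cite{Di}, this rank is zero when the nodes impose
independent conditions on forms of degree $(n+1)d/2-n-2$. Our nodes already do
so on linear forms.
\end{proof}

Suppose that the diagonal of $\widetilde X$ is $2$-split. Then so is that of
$X$. By Lemma~\ref{lemma:specialization}, so is that of the anisotropic quadric
$Q$ given by $g=0$. Hence some closed subset $D\subsetneq Q$ has a point of odd
degree over $\Bbbk(Q)$. By Springer's theorem all closed points of $D$ have
even degree over $\Bbbk$. Karpenko and Merkurjev \cite{KM} proved that a
complete variety with these two properties has dimension at least
$\dim Q-i_1(g)+1$, where $i_1$ is the first Witt index.

It remains to see that $i_1(g)=1$. Let $g'=g-t_{n+1}\ell_{n+1}^2$, a form in
$n+1$ variables over $\Bbbk'=\C((t_1))\cdots((t_n))$. Let $y$ be a vector of
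indeterminates, and embed $\Bbbk$ in $\Bbbk'(y)((s))$ by
$t_{n+1}\mapsto-s^2g'(y)$. Over this field $g$ is isotropic, while its subform
$g'$ of codimension one is not. So $i_1(g)=1$ and $\dim D\ge\dim Q$, which is
absurd.

Thus Theorem~\ref{theorem:main} applies to $\widetilde X$, and no hypersurface
in $S$ is ruled. This proves Theorem~\ref{theorem:nodal}.

\begin{thebibliography}{BBPZ}

\bibitem[AMS]{AMS} M.~Abouzaid, M.~McLean, I.~Smith,
\emph{Gromov--Witten invariants in complex and Morava-local $K$-theories},
Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[AB]{AB} O.~Antol\'in-Camarena, T.~Barthel,
\emph{A simple universal property of Thom ring spectra},
J. Topol. \textbf{12} (2019).

\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, \emph{Chiral algebras},
Amer. Math. Soc., 2004.

\bibitem[BBPZ]{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka,
Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces},
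arXiv:2611.15702.

\bibitem[CL]{CL} A.~Chatzistamatiou, M.~Levine,
\emph{Torsion orders of complete intersections},
Algebra Number Theory \textbf{11} (2017).

\bibitem[Ch]{Ch} I.~Cheltsov, \emph{Non-rational nodal quartic threefolds},
Pacific J. Math. \textbf{226} (2006).

\bibitem[CTP]{CTP} J.-L.~Colliot-Th\'el\`ene, A.~Pirutka,
\emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[DL]{DL} J.~Denef, F.~Loeser,
\emph{Germs of arcs on singular algebraic varieties and motivic integration},
Invent. Math. \textbf{135} (1999).

\bibitem[Di]{Di} A.~Dimca,
\emph{Betti numbers of hypersurfaces and defects of linear systems},
Duke Math. J. \textbf{60} (1990).

\bibitem[EGS]{EGS} P.~Engel, O.~de Gaay Fortman, S.~Schreieder,
\emph{Matroids and the integral Hodge conjecture for abelian varieties},
arXiv:2507.15704.

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, Springer, 1998.

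\bibitem[Gi]{Gi} A.~Givental, \emph{Equivariant Gromov--Witten invariants},
Int. Math. Res. Not. (1996).

\bibitem[HM]{HM} C.~Heyer, L.~Mann,
\emph{6-functor formalisms and smooth representations}, arXiv:2410.13038.

\bibitem[Ho]{Ho} J.~Hotchkiss,
\emph{The rationality problem for hypersurfaces of degree at least five},
arXiv:2610.10509.

\bibitem[HLR]{HLR} J.~Hu, T.-J.~Li, Y.~Ruan,
\emph{Birational cobordism invariance of uniruled symplectic manifolds},
Invent. Math. \textbf{172} (2008).

\bibitem[IM]{IM} V.~Iskovskikh, Yu.~Manin,
\emph{Three-dimensional quartics and counterexamples to the L\"uroth problem},
Mat. Sb. \textbf{86} (1971).

\bibitem[KV]{KV} M.~Kapranov, E.~Vasserot,
\emph{Vertex algebras and the formal loop space},
Publ. Math. IH\'ES \textbf{100} (2004).

\bibitem[KM]{KM} N.~Karpenko, A.~Merkurjev,
\emph{Essential dimension of quadrics}, Invent. Math. \textbf{153} (2003).

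\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu,
\emph{Birational invariants from Hodge structures and quantum multiplication},
arXiv:2508.05105.

\bibitem[Lu]{Lu} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mb]{Mb} R.~Mboro,
\emph{Remarks on approximate decompositions of the diagonal},
arXiv:1708.02422.

\bibitem[Me]{Me} M.~Mella, \emph{Birational geometry of quartic 3-folds II: the
importance of being $\mathbb Q$-factorial}, Math. Ann. \textbf{330} (2004).

\bibitem[Ot]{Ot} J.~C.~Ottem,
\emph{A remark on cohomological and Chow decompositions of the diagonal},
arXiv:2611.31152.

\bibitem[Sc]{Sc} S.~Schreieder,
\emph{Stably irrational hypersurfaces of small slopes},
J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[TZ]{TZ} Yu.~Tschinkel, Z.~Zhang, \emph{Universal torsors over quartic
del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[Vi]{Vi} A.~Vishik, \emph{Isotropic and numerical equivalence for Chow
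groups and Morava $K$-theories}, Invent. Math. \textbf{237} (2024).

\bibitem[V1]{V1} C.~Voisin,
\emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds},
Adv. Stud. Pure Math. \textbf{45} (2006).

\bibitem[V2]{V2} C.~Voisin,
\emph{Unirational threefolds with no universal codimension 2 cycle},
Invent. Math. \textbf{201} (2015).

\bibitem[V3]{V3} C.~Voisin,
\emph{On the universal $\CH_0$ group of cubic hypersurfaces},
J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem[Vo]{Vo} M.~Volpe, \emph{The six operations in topology},
arXiv:2110.10212.

\end{thebibliography}

\end{document}
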